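\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\p}{{\partial}}
\newcommand{\om}{{\omega}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\Si}{{\Sigma}}
\newcommand{\Ham}{{\rm Ham}}
\newcommand{\osc}{{\rm osc}\,}
\newcommand{\proof}[1]{\noindent{\bf Proof#1:\ }}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\par\nopagebreak}
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Curve-shortening and the growth\\ of Hamiltonian flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}
\medskip

Consider an autonomous, compactly supported Hamiltonian flow on a surface of
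finite genus and finite area $A$. We show that its Hofer norm either grows
linearly with time or never exceeds $2A$. This answers, for all closed
surfaces, Polterovich's question on one-parameter subgroups of intermediate
growth. The answer was known for the sphere, with the bound $19A$, and for
surfaces of infinite area. Our bound does not depend on the genus, and holds
for Hamiltonians which are only continuous. On a closed surface of positive
genus it cannot be lowered below $A$. The proof is a curve-shortening
procedure, applied in turn to the discs of each size which are bounded by
level curves of the Hamiltonian.

\section{Introduction}

Let $(\Si,\om)$ be a connected surface without boundary, equipped with an area
form, and write $\Ham^c(\Si)$ for its group of compactly supported Hamiltonian
diffeomorphisms. Following Hofer~\cite{HOF}, one gives the path generated by
$\{H_t\}_{t\in[0,1]}$ the length
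$$
\int_0^1 \osc H_t\,dt,\qquad \osc H=\max H-\min H,
$$
and defines $\|\phi\|$ to be the infimum of the lengths of the paths from the
identity to $\phi$. This norm is invariant under conjugation, so that
\begin{equation}\label{eq:comm}
\|\phi\,\sigma\,\phi^{-1}\sigma^{-1}\|\;\le\;2\,\|\sigma\|
\qquad\mbox{for all }\phi,\sigma .
\end{equation}

We will be concerned with the flow $\phi_H^t$ of an autonomous Hamiltonian
$H$, whose time-$1$ map we denote by $\phi_H$. The function
$t\mapsto\|\phi_H^t\|$ is subadditive, and so has a {\bf growth rate}
$$
\rho(H)=\lim_{t\to\infty}\frac{\|\phi_H^t\|}{t}
=\inf_{t>0}\frac{\|\phi_H^t\|}{t}.
$$
If $\rho(H)>0$ the norm grows linearly. Polterovich asked whether a flow with
$\rho(H)=0$ can be unbounded, that is, whether there are one-parameter
subgroups of {\bf intermediate growth}: see~\cite[Chapter 8]{P2}
and~\cite[Question 1.1]{BFPS}.

Polterovich and Siburg~\cite{PSI} showed that there are none on a surface of
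infinite area. Finite area is harder, because there is no room in which to
spread a Hamiltonian out. Indeed, the Lagrangian links studied by
Mak--Smith~\cite{MAS}, Polterovich--Shelukhin~\cite{PSH} and
Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith~\cite{CHMSS} give
infinitely many independent reasons for a flow supported in a small disc to
grow linearly. The case of the sphere was settled by Buhovsky, Feuerstein,
Polterovich and Shelukhin~\cite{BFPS}. They proved that if $H$ is of class
$C^2$ and $\rho(H)=0$, then the norm of $\phi_H^t$ is at most $19$ times the
area. They expected the dichotomy between linear and bounded growth to hold on
the other surfaces too, though not necessarily with a bound independent of
$H$, and they raised the problem of improving the constant. In this paper we
prove the dichotomy on all surfaces of finite genus and finite area, with one
bound which serves for all of them.

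\subsection{The dichotomy}

The path $\phi_K^{-t}\phi_H^t$ is generated by $(H-K)\circ\phi_K^t$. Therefore
\begin{equation}\label{eq:lip}
\big|\,\|\phi_H\|-\|\phi_K\|\,\big|\le\osc(H-K),\qquad
|\rho(H)-\rho(K)|\le\osc(H-K).
\end{equation}
It follows that $\|\phi_H^t\|$ and $\rho(H)$ make sense for every continuous
$H$ with compact support. The flow then lies in the completion of
$\Ham^c(\Si)$. By the genus of an open surface we mean the supremum of the
genera of its compact subsurfaces. Here is our main result.

\begin{theorem}\label{thm:main}
Let $\Si$ have finite genus and finite area $A$, and let $H$ be a continuous
function on $\Si$ with compact support. Then either $\rho(H)>0$, or
$$
\|\phi_H^t\|\le 2A\qquad\mbox{for all }t\in\R .
$$
In particular, no closed surface has a one-parameter subgroup of intermediate
growth.
\end{theorem}

Thus linear growth can be recognised in finite time.

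\begin{cor}
On such a surface, a flow which satisfies $\|\phi_H^t\|>2A$ for a single value
of $t$ grows linearly. Further, if $H$ is a uniform limit of Hamiltonians with
bounded flows, then the flow of $H$ is bounded.
\end{cor}

The second statement follows from~(\ref{eq:lip}). The next result shows that
our constant is within a factor $2$ of the truth.

\begin{prop}\label{prop:example}
Let $\Si$ be closed, of positive genus and area $A$. For each $\eps>0$ there
is a smooth $H$ whose flow is bounded and for which $\|\phi_H\|>A-\eps$.
\end{prop}

\begin{remark}\rm
(i) The norm used in~\cite{BFPS} is defined by $\max|H_t|$ for Hamiltonians of
mean zero, and is no larger than ours. So on the sphere
Theorem~\ref{thm:main} replaces $19$ by $2$, and also removes the smoothness
hypothesis.

\noindent
(ii) We do not determine the best constant. Nor do we treat open surfaces of
finite area and infinite genus. The reason is that the constant in
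Proposition~\ref{prop:profile} depends on the genus.
\end{remark}

\subsection{An estimate for the time-$1$ map}

Theorem~\ref{thm:main} comes from an inequality which holds for all $H$. A
{\bf disc} will mean a smoothly embedded closed disc $D\subset\Si$, and $|D|$
will be its area. The following quantity measures how far $H$ can rise or fall
inside a small disc.

\begin{definition}\rm
For $a>0$, let $\delta_H(a)$ be the supremum of
$\min_{z\in\p D}|H(x)-H(z)|$ over all discs $D$ with $|D|\le a$ and all
$x\in D$.
\end{definition}

\begin{theorem}\label{thm:est}
Given integers $g\ge0$ and $m\ge1$ there is a constant $C$ with the following
property. If $\Si$ has genus $g$ and area $1$, and $H$ is continuous with
compact support, then
$$
\|\phi_H\|\;\le\;2+C\rho(H)+2\,\delta_H(2^{-m}).
$$
\end{theorem}

The proof is based on the curve-shortening procedure of Lalonde and
McDuff~\cite[Proposition 2.2]{LM}, which is related to a trick of
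Sikorav~\cite{S}. They split off part of a Hamiltonian and carry it to a
disjoint place by a map $\sigma$, so as to reduce the oscillation.
By~(\ref{eq:comm}) this costs at most $2\|\sigma\|$, however large the part
which is moved.

We approximate $H$ by a staircase, whose steps are essentially the indicator
functions of discs, and sort these discs by area into the ranges $(b/2,b]$,
$b=1,\frac12,\frac14,\dots$. The steps in one range can all be carried into a
single disc at a cost of $2b$, and at no cost when $b=1$. These costs add up
to $2$. Once the steps lie on top of one another they nearly cancel, since
what is left over is detected by Lagrangian links and so is bounded by a
multiple of $\rho(H)$.

The idea of comparing $H$ with a radial function, and the plan of combining
Sikorav's trick with links, are due to~\cite{BFPS}, where the radial function
is called the symmetrization of $H$. Our argument differs in three ways. We
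move any number of discs of unequal areas by one map, whose norm is about the
largest of the areas. We shorten each range separately and discard the small
discs, so that we never need to control the symmetrization near area $0$; this
is why continuity suffices. Finally, we use links in a double cover to obtain
the lower bounds in positive genus.

\subsection{Organization of the paper}

The curve-shortening procedure is described in \S2, and is elementary. In \S3
we derive the lower bounds for $\rho$ from known results in Floer theory.
These two sections are independent, apart from notation and two standard facts
about discs. They are combined in \S4 to prove Theorems~\ref{thm:est}
and~\ref{thm:main}. Proposition~\ref{prop:example} is proved in \S5. From now
on we rescale $\om$ so that $\Si$ has area $1$.

\section{Curve-shortening in a family of discs}

In this section we show how to gather Hamiltonians supported in disjoint discs
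into one of the discs. Let $D(b)\subset\R^2$ be the closed round disc of area
$b$ about the origin, and put $s=\pi r^2$. A {\bf chart} of area $b$ is a
symplectic embedding $e:D(b)\to\Si$. If $f$ is a smooth function on
$[0,\infty)$ which vanishes on $[b,\infty)$, we write $f_e$ for the function
on $\Si$ which equals $f\circ s\circ e^{-1}$ on the image of $e$ and is zero
elsewhere. We call $f_e$ {\bf radial}. Functions which are radial in the same
chart have commuting flows.

We use two standard consequences of Moser's theorem; compare~\cite{EPP}.

\begin{description}
\item[(D1)] Given discs $D_1,\dots,D_r$, each contained in the interior of the
next, there is a chart with image $D_r$ which takes $D(|D_i|)$ onto $D_i$ for
all $i$.
\item[(D2)] There are charts of every area $b<1$. If $e_1,\dots,e_N$ are
charts with disjoint images, and $e_1',\dots,e_N'$ are charts of the same
respective areas with disjoint images, then there is $\theta\in\Ham^c(\Si)$
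with $\theta\circ e_p'=e_p$ for all $p$.
\end{description}

\begin{lemma}\label{le:shift}
Let $e_1,\dots,e_N$ be charts with disjoint images and with areas
$b_1\ge\dots\ge b_N$. For each $\eps>0$ there is $\sigma\in\Ham^c(\Si)$ such
that $\|\sigma\|\le b_1+\eps$ and
$$
\sigma\circ e_{p+1}=e_p\quad\mbox{on }D(b_{p+1}),\qquad 1\le p<N.
$$
\end{lemma}

\proof{} By (D2) and the invariance of the norm under conjugation, it is
enough to construct one family of charts with these areas for which the
conclusion holds. We will stand the discs side by side as columns of
decreasing height, and close up each row into a circle.

The images are disjoint closed discs, so $\sum b_p<1$. Choose
$\kappa\in(0,\eps/3)$ with $\sum b_p+N\kappa<1$, and let
$J=(-\kappa,b_1+2\kappa)$. The step function
$$
n(y)=\#\{p:\ 0\le y\le b_p+\kappa\}
$$
has integral less than $1$. Hence there is a smooth positive function
$T\ge n$ with $\int_J T<1$. Let $Z$ be the quotient of $\R\times J$ by the map
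$(x,y)\mapsto(x+T(y),y)$, which preserves $dx\wedge dy$. In the coordinates
$x/T(y)$ and $\int^y T$, one sees that $Z$ is a standard annulus of area
$\int_JT$. We may therefore identify it with a concentric annulus in some
chart of $\Si$.

Consider the columns
$$
Q_p=(p-1,p)\times(0,b_p+\kappa),\qquad 1\le p\le N.
$$
Since $T(y)\ge p$ whenever $0<y<b_p+\kappa$, they embed disjointly in $Z$. The
rectangles $(0,1)\times(0,b_p+\kappa)$ are nested and have areas greater than
$b_p$. So by (D1) there is a symplectic embedding $\iota:D(b_1)\to Q_1$ with
$$
\iota(D(b_p))\subset(0,1)\times(0,b_p+\kappa)\qquad\mbox{for all }p.
$$
Let $e_p'$ be the restriction of $\iota$ to $D(b_p)$, followed by translation
through $(p-1,0)$. Its image lies in $Q_p$.

Finally, choose a monotone function $h(y)$ on $J$, constant near both ends and
with $|h'|\le1$, whose flow is $(x,y)\mapsto(x-t,y)$ for
$0\le y\le b_1+\kappa$. Extend $h$ by constants to the two components of
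$\Si-Z$, normalising it to vanish on the outer one. Then
$\osc h\le b_1+3\kappa$, and $\phi_h\circ e'_{p+1}=e'_p$ on $D(b_{p+1})$. \QED

\begin{prop}\label{prop:short}
Let $e_1,\dots,e_N$ be charts with disjoint images and with areas at most $b$,
and let $G=\sum_p (f_p)_{e_p}$ be a sum of radial functions. Then
$$
\|\phi_G\|\;\le\;\osc(f_1+\dots+f_N)+2b .
$$
When $N=1$ the term $2b$ may be omitted.
\end{prop}

\proof{} The last statement is clear. In general, number the charts so that
their areas $b_p$ do not increase, and take $\sigma$ as in
Lemma~\ref{le:shift}. The function $k_p=f_p+\dots+f_N$ vanishes on
$[b_p,\infty)$, and so we may define
$$
K=\sum_{p\ge2}(k_p)_{e_p}.\qquad\mbox{Then}\qquad
K\circ\sigma^{-1}=\sum_{p\ge2}(k_p)_{e_{p-1}}.
$$
Because $f_p=k_p-k_{p+1}$, with $k_{N+1}=0$, we find that
$$
G=(k_1)_{e_1}+K-K\circ\sigma^{-1}.
$$
Each of the three terms on the right is a sum of functions which are radial in
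the charts $e_p$. Their flows therefore commute, and
$$
\phi_G=\phi_{(k_1)_{e_1}}\cdot\big(\phi_K\,\sigma\,\phi_K^{-1}\sigma^{-1}\big).
$$
By~(\ref{eq:comm}), $\|\phi_G\|\le\osc k_1+2(b+\eps)$. Now let $\eps\to0$.
\QED

Telescoping products of this kind are familiar from~\cite{S} and~\cite{BIP}.
What matters here is that the cost depends neither on $N$ nor on the size of
the functions $f_p$.

\section{Lower bounds for the growth rate}

We now explain what $\rho$ detects. There are two cases to consider, according
to whether the level curves are contractible or not. When $\Si$ is closed we
write $\bar H$ for the mean value of $H$. We will use the fact that
$\pi_1(\Ham(\Si))$ is trivial for closed surfaces of positive genus, and has
order $2$ for the sphere~\cite[Chapter 7]{P2}.

\subsection{Non-contractible level curves}

\begin{theorem}[Polterovich, \cite{P1}, {\cite[Chapter 7]{P2}}]\label{thm:pol}
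Let $\Si$ be closed, and let $\gamma\subset\Si$ be a non-contractible embedded
circle. If $H$ is smooth, has mean zero, and is at least $c$ on $\gamma$, then
$\|\phi_H\|\ge c$.
\end{theorem}

\begin{lemma}\label{le:ess}
Suppose that the smooth function $H$ is constant on a non-contractible
embedded circle $\gamma$. If $\Si$ is closed then
$|H(\gamma)-\bar H|\le\rho(H)$, and if $\Si$ is open then
$|H(\gamma)|\le2\rho(H)$.
\end{lemma}

\proof{} When $\Si$ is closed, Theorem~\ref{thm:pol} applied to
$\pm t(H-\bar H)$ gives
\begin{equation}\label{eq:ess}
t\,|H(\gamma)-\bar H|\le\|\phi_H^t\|\qquad\mbox{for all }t>0 .
\end{equation}
When $\Si$ is open, consider a path of length $\ell$ from the identity to
$\phi_H^t$. Choose a compact connected subsurface $\Si_0$ whose interior
contains $\gamma$ and the supports of $H$ and of the Hamiltonian of this path.
Glue a one-holed torus to each boundary circle of $\Si_0$, and extend the area
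form. In the resulting closed surface $\gamma$ is still non-contractible,
since a disc bounded by $\gamma$ could not contain any of the new pieces. The
new pieces also contain non-contractible circles on which $H=0$.
Applying~(\ref{eq:ess}) to $\gamma$ and to one of these, we obtain
$t|H(\gamma)|\le2\ell$. The result follows. \QED

\subsection{Radial functions}

A {\bf link} in a closed surface is a union $L=L_1\cup\dots\cup L_r$ of
disjoint embedded circles, such that the components of its complement have
planar closures $B_j$. Let $n_j$ be the number of boundary circles of $B_j$.
The link is {\bf monotone} if there is $\eta\ge0$ such that
$$
{\rm area}(B_j)+2\eta\,(n_j-1)
$$
does not depend on $j$.

\begin{theorem}[{\cite[Theorem 1.13]{CHMSS}}]\label{thm:link}
To each monotone link $L$ in a closed surface one can associate a real valued
function $c_L$ of time-dependent Hamiltonians, with the following properties.
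\begin{description}
\item[(i)] $|c_L(H)-c_L(K)|\le\int_0^1\max|H_t-K_t|\,dt$.
\item[(ii)] If $H_t$ equals the constant $h_i$ on $L_i$ for each $i$ and $t$,
then $c_L(H)=\frac1r\sum_i h_i$.
\item[(iii)] If $H$ and $K$ have mean zero at all times and generate paths
which are homotopic with fixed endpoints, then $c_L(H)=c_L(K)$.
\end{description}
\end{theorem}

\begin{cor}\label{cor:link}
Let $\Si$ be closed, let $\pi:\widehat\Si\to\Si$ be a connected finite cover,
and let $L$ be a monotone link in $(\widehat\Si,\pi^*\om)$. Suppose that $F$
is a smooth function on $\Si$ such that $F\circ\pi$ equals a constant $h_i$ on
each $L_i$. Then
$$
\Big|\frac1r\sum_i h_i-\bar F\Big|\le\rho(F).
$$
\end{cor}

\proof{} Take any path of length $\ell$ from the identity to $\phi_F^t$. Its
pointwise square is generated by a Hamiltonian $K$ of mean zero, and has
length at most $2\ell$. Since $\pi_1(\Ham(\Si))$ has order at most $2$, this
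square is homotopic to the path generated by $2t(F-\bar F)$. The homotopy
lifts to $\widehat\Si$. Hence, by (ii) and (iii),
$$
c_L(K\circ\pi)=2t\Big(\frac1r\sum_i h_i-\bar F\Big).
$$
On the other hand $c_L(0)=0$, and so (i) shows that
$|c_L(K\circ\pi)|\le2\ell$. \QED

\begin{prop}\label{prop:profile}
Given $g\ge0$ and $a>0$ there is a constant $C_1$ with the following property.
Let $F=f_e$ be a radial function on a surface $\Si$ of genus $g$ and area $1$.
If $\Si$ is the sphere, suppose that $f$ vanishes on $[\frac12,\infty)$. Then
$$
\sup_{s\ge a}|f(s)|\;\le\;C_1\,\rho(F).
$$
\end{prop}

\proof{} By (D2), $\rho(f_e)$ does not depend on the chart. We may therefore
take the area of $e$ to be as close to $1$ as we need. In the first two steps
$\Si$ is closed.

\step{Step 1. Construction of the links.}

Observe first that $|\bar F|\le\rho(F)$. If $g>0$, this follows by applying
Lemma~\ref{le:ess} to a circle outside the chart. On the sphere, apply
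Corollary~\ref{cor:link} to the circle $s=\frac12$.

Fix $u\in(0,1)$, with $u<\frac12$ if $g=0$. Let $k$ be the integer with
$ku<1\le(k+1)u$, and note that $k-1+2g\ge1$. Put
$$
2\eta=\frac{(k+1)u-1}{k-1+2g},\qquad d=u-2\eta .
$$
Then
\begin{equation}\label{eq:eta}
0\le2\eta<\frac{u}{k-1+2g},
\end{equation}
so that $0<d\le u$. Take a chart $e$ of area greater than $ku$, and consider
the $k$ circles
$$
s=u+jd,\qquad 0\le j\le k-1 .
$$
Add to them $g$ disjoint circles $\beta_1,\dots,\beta_g$, lying outside the
chart, such that $\Si-\cup\beta_i$ is connected and planar. Cutting $\Si$
along all these circles gives a disc of area $u$, then $k-1$ annuli of area
$d$, and one more planar piece, which has $2g+1$ boundary circles and area
$1-u-(k-1)d$. The monotonicity condition holds for these pieces, because
$d+2\eta=u$ and
$$
1-u-(k-1)d+4g\eta=1-ku+2\eta\,(k-1+2g)=u .
$$

If $g=0$ we have a monotone link. If $g>0$ the last piece lies on both sides
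of each $\beta_i$, and so its closure is not planar. To remedy this, take two
copies of $\Si$ cut open along the $\beta_i$, and glue the left bank of each
$\beta_i$ in either copy to the right bank in the other. This gives a
connected double cover $\widehat\Si$. Our circles lift to $2(k+g)$ circles,
and the closures of the complementary regions are two copies of each of the
pieces listed above. Thus the lifted circles form a monotone link.

In both cases Corollary~\ref{cor:link} applies. Since $F$ vanishes on the
$\beta_i$ and $|\bar F|\le\rho(F)$, it gives
\begin{equation}\label{eq:sum}
\Big|\sum_{j=0}^{k-1}f(u+jd)\Big|\;\le\;2(k+g)\,\rho(F).
\end{equation}

\step{Step 2. Descending induction on the area.}

Write $M(a)=\sup_{s\ge a}|f(s)|$. If $k-1+2g\ge2$, then $d>u/2$
by~(\ref{eq:eta}). Hence each term in~(\ref{eq:sum}) with $j\ge1$ is at most
$M(3u/2)$ in absolute value. The only other case is $g=0$, $k=2$. Here
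$u+d=1-u>\frac12$, and so the term with $j=1$ vanishes. Since $k<1/u$, we
obtain
$$
|f(u)|\le2\Big(\frac1u+g\Big)\rho(F)+\frac1u\,M(3u/2).
$$
This also holds for the positive values of $u$ which were excluded in Step~1,
since there $f(u)=0$. The right hand side does not increase with $u$, so that
$$
M(a)\le2\Big(\frac1a+g\Big)\rho(F)+\frac1a\,M(3a/2)\qquad\mbox{for all }a>0.
$$
But $M(a)=0$ for $a\ge1$. Iterating finitely many times, we bound $M(a)$ by a
multiple of $\rho(F)$ which depends only on $a$ and $g$.

\step{Step 3. Open surfaces.}

Let $\Si$ be open. Fix a closed surface $\Si'$ of genus $g+1$ and area $1$,
and let $F'$ be a radial function on $\Si'$ defined by the same $f$. By
Step~2, it suffices to show that $\|\phi_{F'}^t\|\le\|\phi_F^t\|$ for all $t$.

Given a path in $\Ham^c(\Si)$ from the identity to $\phi_F^t$, choose a
compact connected subsurface $\Si_0$ of genus $g$, whose interior contains the
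chart and the support of the Hamiltonian of the path. It has area less than
$1$. Glue a one-holed torus to one boundary circle and discs to the others,
and extend the area form so that the total area is $1$. By Moser's theorem and
(D2), the result may be identified with $\Si'$ in such a way that $F$ becomes
$F'$. The given path then becomes a path of the same length from the identity
to $\phi_{F'}^t$. \QED

\begin{remark}\rm
When $g=0$ these are the links used in~\cite{PSH,BFPS}. Links consisting of
contractible circles together with $g$ non-separating ones were considered by
Mak and Trifa~\cite{MT}. We pass to the double cover so as to need nothing
beyond Theorem~\ref{thm:link}.
\end{remark}

\section{Bounded and linear growth}

We can now put the upper and lower bounds together. We prove the estimate
first, and then deduce the dichotomy from it.

\subsection{Proof of Theorem~\ref{thm:est}}

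Clearly $|\delta_H(a)-\delta_K(a)|\le\osc(H-K)$. In view of~(\ref{eq:lip}), we
may therefore assume that $H$ is smooth. Write $\rho=\rho(H)$, and fix
$\eps>0$.

\step{Step 1. Approximation by a staircase.}

By Sard's theorem there is $\lambda\in(0,1)$ such that all the numbers
$(l+\lambda)\eps$, $l\in\Z$, are regular values of $H$. None of them is zero,
and so the corresponding level sets form a finite union $\Gamma$ of disjoint
circles. Define a function $H^\eps$ on $\Si-\Gamma$ by
$$
H^\eps=l\eps\qquad\mbox{where}\qquad(l-1+\lambda)\eps<H<(l+\lambda)\eps .
$$
Then $|H-H^\eps|\le\eps$, and $H^\eps$ jumps by $\pm\eps$ across each circle
of $\Gamma$.

For each contractible circle of $\Gamma$ let $D_i$ be the disc which it
bounds. On the sphere we choose the disc so that $|D_i|\le\frac12$. Any two of
the $D_i$ are disjoint or nested. For otherwise they would overlap and cover
$\Si$, so that $\Si$ would be a sphere and their areas would add up to more
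than $1$. Let $c_i=\pm\eps$ be the jump of $H^\eps$ as one enters $D_i$. Then
\begin{equation}\label{eq:stair}
H^\eps=E+\sum_i c_i\,1_{D_i},
\end{equation}
where $E$ is locally constant on the complement of the non-contractible
circles of $\Gamma$.

We claim that $\osc E\le4\rho+2\eps$. If there are no non-contractible
circles, $E$ is constant. Otherwise, each component of their complement is
adjacent to one of them, say $\gamma$. Since $\gamma$ meets no $D_i$, we have
$E=H^\eps$ near $\gamma$. Thus each value of $E$ is within $\eps$ of some
$H(\gamma)$, and the claim follows from Lemma~\ref{le:ess}.

\step{Step 2. Sorting the discs and smoothing the steps.}

For $j\ge0$ let
$$
W_j=\{i:\ 2^{-j-1}<|D_i|\le2^{-j}\}.
$$
The discs which are maximal among those indexed by $W_j$ are disjoint. None of
them can contain two disjoint discs indexed by $W_j$, since these would have
total area greater than $2^{-j}$. So the discs of $W_j$ which lie in a given
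maximal one form a nested sequence. By (D1) we may choose a chart onto this
maximal disc in which they are all round and concentric. Restricting these
charts, we obtain for every $i$ a chart $e_i$ with image $D_i$.

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. For small $w>0$ put
$$
\chi_i(s)=\chi\Big(\frac{|D_i|-s}{w}\Big),\qquad
G_j=\sum_{i\in W_j}c_i\,(\chi_i)_{e_i},\qquad G=\sum_{j\ge0}G_j .
$$
We choose $w$ so small that
\begin{description}
\item[(a)] the collars $e_i(\{|D_i|-w\le s\le|D_i|\})$ are pairwise disjoint;
and
\item[(b)] $|D_i|\ge2^{-j-1}+w$ whenever $i\in W_j$.
\end{description}
By (a), the flows $\phi_i^t$ of the functions $c_i(\chi_i)_{e_i}$ have
disjoint supports, and so commute. Also by (a), any sum of these functions
differs by at most $\eps$ from the corresponding sum of the $c_i1_{D_i}$.
Together with Step~1, this shows that $\osc(H-G)\le4\rho+6\eps$. Hence,
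by~(\ref{eq:lip}),
\begin{equation}\label{eq:HG}
\|\phi_H\|\le\|\phi_G\|+4\rho+6\eps,\qquad \rho(G)\le5\rho+6\eps .
\end{equation}

\step{Step 3. The steps nearly cancel.}

Put $f=\sum_i c_i\chi_i$, and let $e$ be a chart whose area is at least that
of every $D_i$. By (D2) there are elements $\theta_i\in\Ham^c(\Si)$ such that
$\theta_i\circ e_i$ is a restriction of $e$. Then
$$
\phi_G^t=\prod_i\phi_i^t,\qquad
\phi_{f_e}^t=\prod_i\theta_i\,\phi_i^t\,\theta_i^{-1}.
$$
By~(\ref{eq:comm}) and invariance under conjugation, the norms of these two
maps differ by at most $2\sum_i\|\theta_i\|$. We have no control over this
number, but it is independent of $t$. Therefore $\rho(f_e)=\rho(G)$. On the
sphere $f$ vanishes on $[\frac12,\infty)$, by our choice of the $D_i$. Thus
Proposition~\ref{prop:profile} and~(\ref{eq:HG}) give
\begin{equation}\label{eq:M}
M:=\sup_{s\ge2^{-m}}|f(s)|\;\le\;C_1(5\rho+6\eps),
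\end{equation}
where $C_1$ depends only on $g$ and $m$.

\step{Step 4. Shortening the flows of the large discs.}

Let $0\le j<m$, and put $f^j=\sum_{i\in W_j}c_i\chi_i$. By (b), this function
is constant on $[0,2^{-j-1}]$, and it vanishes on $[2^{-j},\infty)$. On the
interval $[2^{-j-1},2^{-j}]$ the functions $\chi_i$ of the smaller discs are
equal to $0$, and by (b) those of the larger discs are equal to $1$. So
$f^j=f-f(2^{-j})$ on this interval. It follows that $\osc f^j\le2M$.

By construction, $G_j$ is a sum of radial functions in the charts of the
maximal discs of $W_j$. These charts are disjoint and have area at most
$2^{-j}$, and the corresponding functions of $s$ add up to $f^j$. When $j=0$
there is at most one such chart. Proposition~\ref{prop:short} now shows that
$$
\|\phi_{G_0}\|\le2M,\qquad
\|\phi_{G_j}\|\le2M+2\cdot2^{-j}\quad(1\le j<m).
$$
Adding, we find that
\begin{equation}\label{eq:large}
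\sum_{j<m}\|\phi_{G_j}\|\le2+2mM .
\end{equation}

\step{Step 5. The small discs.}

Call $D_i$ small if $|D_i|\le2^{-m}$, and let $G'=\sum_{j\ge m}G_j$. This
function vanishes outside the small discs. Let $D$ be a maximal small disc,
let $x\in D-\Gamma$, and let $z$ be a point just outside $D$. In
formula~(\ref{eq:stair}), both $E$ and the indicator functions of the discs
which are not small are constant near $D$. Hence
$$
\sum_{D_i\ {\rm small}}c_i\,1_{D_i}(x)=H^\eps(x)-H^\eps(z).
$$
The right hand side is within $2\eps$ of $H(x)-H(\p D)$, which is at most
$\delta_H(2^{-m})$ in absolute value. Therefore
$|G'|\le\delta_H(2^{-m})+3\eps$ everywhere, and
\begin{equation}\label{eq:small}
\|\phi_{G'}\|\le2\,\delta_H(2^{-m})+6\eps .
\end{equation}

\step{Step 6. Conclusion.}

Since $\phi_G=\phi_{G_0}\cdots\phi_{G_{m-1}}\phi_{G'}$, the
inequalities~(\ref{eq:HG})--(\ref{eq:small}) combine to give
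$$
\|\phi_H\|\le2+2mC_1(5\rho+6\eps)+2\,\delta_H(2^{-m})+4\rho+12\eps .
$$
Letting $\eps\to0$, we obtain the theorem with $C=10mC_1+4$. \QED

\subsection{Proof of Theorem~\ref{thm:main}}

The continuity of $H$ enters through the following lemma.

\begin{lemma}\label{le:delta}
If $H$ is continuous and has compact support, then $\delta_H(a)\to0$ as
$a\to0$.
\end{lemma}

\proof{} We may suppose that the support $X$ of $H$ is not empty. Fix
$\eps>0$, and for $x\in\Si$ let $U_x$ be the component of the open set
$\{|H-H(x)|<\eps\}$ which contains $x$. Cover $X$ by finitely many non-empty
connected open sets on which $H$ oscillates by less than $\eps$, and let $a_0$
be the smallest of their areas. Then $U_x$ has area at least $a_0$ for every
$x\in X$. If $x\notin X$, the component of $\Si-X$ which contains $x$ has a
boundary point $x'\in X$. Since $H(x')=0=H(x)$, we have $U_x=U_{x'}$, and the
same bound holds.

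Now let $D$ be a disc with $|D|<a_0$, and let $x\in D$. The connected set
$U_x$ is not contained in $D$, and so it meets $\p D$. Thus
$\delta_H(a)\le\eps$ for all $a<a_0$. \QED

Suppose that $\rho(H)=0$, and fix $t\in\R$. Then $\rho(tH)=0$ and
$\delta_{tH}=|t|\,\delta_H$. Applying Theorem~\ref{thm:est} to $tH$, we find
that
$$
\|\phi_H^t\|\le2+2\,|t|\,\delta_H(2^{-m})\qquad\mbox{for every }m\ge1 .
$$
The constant $C$, which depends on the genus and on $m$, has disappeared. By
Lemma~\ref{le:delta} the last term tends to $0$ as $m\to\infty$. Hence
$\|\phi_H^t\|\le2$, which is the required bound for a surface of area $1$.
\QED

\section{A bounded flow which travels far}

It remains to prove Proposition~\ref{prop:example}. We use a theorem of McDuff
and Slimowitz~\cite{MS}. Let $H$ be a smooth autonomous Hamiltonian on a
closed symplectic manifold. Suppose that neither its flow, nor the linearized
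flow at any critical point, has a non-constant closed trajectory in time at
most $1$. Then the path $\{\phi_H^t\}_{t\in[0,1]}$ has the least length among
all paths homotopic to it with fixed endpoints.
\medskip

\proof{ of Proposition~\ref{prop:example}} We may assume that $\eps<1$. Choose
$b$ with $(1-\eps)/2<b<\frac12$, and two charts $e_1,e_2$ of area $b$ with
disjoint images. Let $f$ be a smooth function which is constant near $0$,
vanishes on $[b,\infty)$, and satisfies
$$
-1<f'\le0,\qquad f(0)>(1-\eps)/2 .
$$
Put $H=f_{e_1}-f_{e_2}$. By Proposition~\ref{prop:short},
$\|\phi_H^t\|\le2b$ for all $t$, so that the flow is bounded.

In unit time the flow turns each circle $s=$ const through the fraction
$|f'(s)|<1$ of a full turn. It therefore has no non-constant closed trajectory
in time at most $1$. Since $f'\le0$, the function $f''$ vanishes wherever $f'$
does, and so the linearized flow at each critical point is the identity. The
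theorem of McDuff and Slimowitz thus applies. Because $\Si$ has positive
genus, all paths from the identity to $\phi_H$ are homotopic. Hence
$$
\|\phi_H\|=\osc H=2f(0)>1-\eps ,
$$
as required. \QED

\end{document}
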